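\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\nmdeg}{nmdeg}

\title[Multiple transitivity in finite Morley rank]{No infinite permutation group of finite Morley rank is $4$-transitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a group $G$ act definably on an infinite set $X$ in a structure of finite Morley rank. We prove that for every $k\ge4$ the space of $G$-orbits on $X^k$ has Morley rank at least $k-3$. The projective line shows that this is sharp. In particular, the action is never $4$-transitive. The proof does not assume the Cherlin--Zilber conjecture. As an application, we obtain an absolute bound on the degree of nonminimality without assuming the Zilber trichotomy.
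\end{abstract}

\maketitle

\section{Introduction}

How transitive can a permutation group be? For finite groups this is Jordan's problem. Only the symmetric and alternating groups are $6$-transitive, and the known proof uses the classification of the finite simple groups. We settle the corresponding problem for infinite groups of finite Morley rank, where the classification of the simple groups (the Cherlin--Zilber conjecture) is not available.

\subsection*{Previous results}
Infinite $4$-transitive groups were known not to exist in the following cases.
\begin{itemize}
\item The stabiliser of four points is trivial (Tits \cite{Ti}, Hall \cite{Ha}) or finite (Yoshizawa \cite{Yo}).
\item The action is algebraic (Knop \cite{Kn}), o-minimal (see \cite[\S5]{FM}), or pseudofinite of finite SU-rank (Freitag \cite{Fr}).
\item The group has finite Morley rank and the set has rank $1$ (Hrushovski \cite{Hr}) or rank $2$ (Alt{\i}nel and Wiscons \cite{AW}).
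\end{itemize}
For arbitrary groups of finite Morley rank, Borovik and Cherlin \cite{BC} bounded the degree of transitivity by a function of $\rk X$. To our knowledge, no bound independent of $\rk X$ was known.

Their theorem in fact bounds \emph{generic} transitivity, where one only asks for a generic orbit on $X^t$. The Borovik--Cherlin conjecture predicts $t\le\rk X+2$. It has been proved for algebraic actions by Freitag and Moosa \cite{FM} in characteristic $0$, using work of Popov \cite{Po}, and by Karhum\"aki and Ramsey \cite{KR} in general. Generic transitivity has no absolute bound, since $\PGL_{n+1}$ is generically $(n+2)$-transitive on $\mathbb P^n$.

\subsection*{New results}

\begin{thm}\label{A}
Let a group $G$ act definably on an infinite set $X$ in a structure of finite Morley rank. Then
\[
\rk(X^k/G)\ge k-3\qquad\text{for every }k\ge4 .
\]
\end{thm}

\begin{cor}\label{B}
Such a group has infinitely many orbits on $X^4$. In particular, it is not $4$-transitive.
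\end{cor}

Both statements are sharp. For an algebraically closed field $K$, the group $\PGL_2(K)$ is $3$-transitive on $\mathbb P^1(K)$, and its orbits on $k$-tuples of distinct points are described by $k-3$ cross-ratios.

Our application concerns a stationary type $p\in S(A)$ of finite Lascar rank $U(p)>1$. Its \emph{degree of nonminimality} $\nmdeg(p)$ is the least $d$ such that $p$ has a nonalgebraic forking extension over $A$ together with $d$ realisations of $p$ \cite{FM}.

\begin{thm}\label{C}
Let $A$ be a parameter set in a totally transcendental theory. Suppose that every non-locally modular minimal type is nonorthogonal to an $A$-definable strongly minimal set $C$ with $C\cap\acl(A)$ infinite. Then $\nmdeg(p)\le3$ for every stationary $p\in S(A)$ with $1<U(p)<\omega$.
\end{thm}

Freitag, Jaoui and Moosa \cite[Theorem 3.1]{FJM} obtained the bound $2$ when the sets $C$ are pure algebraically closed fields. Without that assumption, and under hypotheses similar to ours, the bound in \cite[Theorem B]{FM} is $U(p)+2$, conditional on the Borovik--Cherlin conjecture.

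We do not classify the $3$-transitive groups, and we do not know whether the bound in Theorem~\ref{C} can be lowered to $2$.

\subsection*{The method}
We start from the key observation of Berkman and Borovik \cite[Lemma 3.1]{BB}, a form of which also appears in \cite{BC}. A definable symmetry of $X^m$ that commutes with $G$ preserves the generic orbit. It is therefore realised, on each tuple of that orbit, by an element of $G$. Berkman and Borovik use this to produce a hyperoctahedral group and decompose a module under its involutions.

Here there is no module, and we pass instead to the fixed points of the torsion elements so produced. A failure of Theorem~\ref{A} is inherited by infinite fixed sets of suitable torsion elements, so in a minimal counterexample those fixed sets are finite. The symmetries $(12)$, $(34)$ and $(234)$ of a generic quadruple then give a contradiction.

\section{Background}

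Our general references are \cite{BN,ABC}. ``Definable'' means interpretable with parameters, and we work in a saturated structure.

If all orbits in Theorem~\ref{A} are finite, then $G^\circ$ acts trivially and the theorem is clear. Otherwise we may restrict to one infinite orbit, which is a coset space of $G$. So we may work in $G$ with its induced structure, where Morley rank is definable and additive.

We write $d(Y)$ for the smallest definable subgroup containing $Y$. We use the following elementary facts without comment. A connected group acting definably on a finite set acts trivially. A definable abelian group without involutions is uniquely $2$-divisible. If $a,b$ are involutions, both invert the abelian group $d(ab)$.

Let $p$ be a prime. A \emph{$p$-torus} is a divisible abelian $p$-group; its definable hull is connected and abelian. A \emph{$p$-unipotent} group is a definable connected nilpotent $p$-group of bounded exponent. A group has \emph{$p^\perp$ type} if it has no nontrivial $p$-unipotent subgroup, or equivalently no infinite elementary abelian $p$-subgroup. A \emph{Sylow $p$-subgroup} is a maximal solvable $p$-subgroup.

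We use the following published results about a group $H$ of finite Morley rank.

\begin{enumerate}
\item[(F1)] If $K\trianglelefteq H$ is definable, every $p$-element of $H/K$ lifts to a $p$-element of $H$ \cite{BN}.

\item[(F2)] A Sylow $p$-subgroup $S$ has a unique maximal $p$-unipotent subgroup $U$ and a unique maximal $p$-torus $T$. The index $[S:UT]$ is finite, and $T$ has finite Pr\"ufer rank \cite[\S6.4]{BN}. Sylow $p$-subgroups are conjugate if $p=2$ \cite[Theorem 10.11]{BN}, or if $H$ has $p^\perp$ type \cite[Theorem 4]{BuC}. In particular, maximal $2$-tori are conjugate. Sylow $2$-subgroups map onto Sylow $2$-subgroups of definable quotients \cite{PW}, so $2^\perp$ type passes to definable quotients.

\item[(F3)] If $H$ is connected of $p^\perp$ type, every $p$-element lies in a $p$-torus \cite[Theorem 3]{BuC}.

\item[(F4)] If $T\le H$ is a $p$-torus, then $N_H(T)/C_H(T)$ is finite \cite[Theorem 6.16]{BN}, so $N_H(T)$ is definable. If $H$ is connected, so is $C_H(T)$ \cite[Theorem 1]{AB}.

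\item[(F5)] Let $H$ be connected. A minimal nontrivial connected definable normal subgroup is abelian, or is simple modulo a finite centre. If $H$ is solvable, all its $p$-unipotent subgroups lie in its Fitting subgroup, which is nilpotent \cite[Chapters 7 and 9]{BN}.

\item[(F6)] If $H$ is simple and not of $2^\perp$ type, it is a simple algebraic group over an algebraically closed field of characteristic $2$ \cite{ABC}. A connected definable group of automorphisms of such a group consists of inner automorphisms \cite[Theorem 8.4]{BN}.
\end{enumerate}

The next two lemmas are of a standard kind. We include proofs for completeness.

\begin{lemma}\label{classes}
A group of finite Morley rank and $p^\perp$ type has finitely many conjugacy classes of elements of order $p$.
\end{lemma}

\begin{proof}
By (F2) it suffices to treat a Sylow $p$-subgroup $S$, which has a normal $p$-torus $T$ of finite index. Fix $s\in S$ of order $p$. The elements $t\in T$ with $(ts)^p=1$ form the subgroup
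\[
K=\{t\in T: t\,t^s\cdots t^{s^{p-1}}=1\}.
\]
Two elements $ts,t's$ are $T$-conjugate when $t\equiv t'$ modulo $[T,s]$. The group $K/[T,s]$ is a section of $T$ of exponent dividing $p$, so it is finite. Hence each coset of $T$ contains finitely many $T$-classes of elements of order $p$.
\end{proof}

The following is a version of Alt{\i}nel's lemma; see \cite{ABC}.

\begin{lemma}\label{alt}
Let $\Gamma=NA$ have finite Morley rank, where $N$ is a connected definable normal subgroup of $2^\perp$ type and $A$ is a connected definable elementary abelian $2$-group. Then $[N,A]=1$.
\end{lemma}

\begin{proof}
Every $2$-unipotent subgroup meets $N$ in a finite group, so has rank at most $\rk(\Gamma/N)=\rk A$. Thus $A$ is a maximal $2$-unipotent subgroup. By (F2), every involution normalises a conjugate of $A$.

If $g$ normalises a conjugate $A'$, then $[g,A']$ is a connected subgroup of the finite group $N\cap A'$. So $g$ centralises $A'$. In particular, it suffices to prove that $A$ is normal.

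Take a counterexample with $\rk N$ minimal. If $A$ centralised $N$ modulo $Z(\Gamma)$, then $AZ(\Gamma)$ would be abelian and normal, and maximality would force $A\trianglelefteq\Gamma$. So $\Gamma/Z(\Gamma)$ is again a counterexample. A connected group modulo a finite centre is centreless. After finitely many such quotients we may therefore assume $Z(\Gamma)=1$.

Let $i$ be an involution, and let $A'$ be a conjugate of $A$ centralised by $i$. Since $i$ is not central, $C_N^\circ(i)<N$. By minimality, $A'$ is central in $C_\Gamma^\circ(i)=C_N^\circ(i)A'$. Hence $A'$ is the only conjugate of $A$ centralised by $i$. Call it $A(i)$. An involution $j$ commuting with $i$ normalises $A(i)$, so $A(j)=A(i)$.

Given $i$, choose an involution $a\in A$ with $aN\ne iN$. By (F1), $d(ai)$ contains an involution $j$, which commutes with $a$ and $i$. So $A(i)=A(j)=A(a)=A$. Taking $i$ in an arbitrary conjugate of $A$ shows that $A$ is normal, a contradiction.
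\end{proof}

\section{A minimal counterexample}

If $X$ has Morley degree $1$, so does $X^m$. A definable group acting on $X$ then has at most one \emph{generic} orbit on $X^m$, that is, an orbit of rank $m\rk X$. We use the observation of \cite{BB} in the following form.

\begin{lemma}\label{sym}
Let $X$ be infinite of degree $1$, and let a definable group $H$ have a generic orbit $O$ on $X^m$. For every $\bar x\in O$ and every $p$-element $\sigma\in\Sym(m)$, there is a $p$-element $h\in H$ with $hx_j=x_{\sigma(j)}$ for all $j$.
\end{lemma}

\begin{proof}
Permuting coordinates commutes with $H$ and preserves rank, so it preserves $O$. The entries of $\bar x$ are distinct. Hence the setwise stabiliser of $\{x_1,\dots,x_m\}$ induces $\Sym(m)$ on that set. Apply (F1).
\end{proof}

Fix $k\ge4$. Suppose that $X$ is infinite and
\[
\rk(X^k/G)<k-3,
\]
with $n=\rk X$ as small as possible. We may replace $G$ by $G^\circ$, restrict to an infinite orbit, and factor out the kernel. None of these operations increases $\rk(X^k/G)$. So we assume that $G$ is connected, transitive and faithful. Then $X$ has degree $1$. We call such a pair a \emph{minimal counterexample}.

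\begin{prop}\label{min}
A minimal counterexample has the following properties.
\begin{enumerate}
\item[(a)] $G$ has a generic orbit on $X^4$.
\item[(b)] Every nontrivial connected definable normal subgroup of $G$ is transitive.
\item[(c)] If $G$ has $p^\perp$ type, every nontrivial $p$-element has finitely many fixed points.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $x_1,\dots,x_k$ be independent generic points of $X$. Let $e_j$ be the rank of the orbit of $x_j$ under the pointwise stabiliser of $x_1,\dots,x_{j-1}$. The tuples $(x_2,\dots,x_{j+1})$ and $(x_1,\dots,x_j)$ have the same type, so $e_{j+1}\le e_j\le n$. The orbit of $(x_1,\dots,x_k)$ has rank $\sum e_j$. Therefore
\[
k-3>\rk(X^k/G)\ge\sum_{j=1}^k(n-e_j)\ge(k-3)(n-e_4).
\]
Thus $e_1=\dots=e_4=n$.

(b) Let $Y$ be an orbit of such a subgroup. It is an infinite block of imprimitivity. If $H$ is its setwise stabiliser, then $Y^k/H\to X^k/G$ is injective. By minimality $\rk Y=n$. Since $X$ has degree $1$, there is only one block.

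(c) It suffices to treat an element $t$ of order $p$. Put $F=\Fix(t)$.

First, $\rk F<n$ (compare \cite[Lemma 1.6]{BC}). By the descending chain condition, some points $y_1,\dots,y_m$ have trivial pointwise stabiliser. If $F$ were generic, each set $\{g\in G:gy_j\in F\}$ would be generic in the connected group $G$. For $g$ in their intersection, $g^{-1}tg$ would fix every $y_j$, giving $t=1$.

Next, the natural map
\[
F^k/C_G(t)\longrightarrow X^k/G
\]
has finite fibres. To see this, fix $z\in X^k$. The point $gz$ lies in $F^k$ exactly when $g^{-1}tg\in G_z$. Suppose $g_1^{-1}tg_1=h^{-1}g_2^{-1}tg_2h$ with $h\in G_z$. Then $g_2hg_1^{-1}$ centralises $t$ and sends $g_1z$ to $g_2z$. So the size of the fibre over $Gz$ is at most the number of classes of elements of order $p$ in $G_z$. This is finite by Lemma~\ref{classes}.

It follows that $\rk(F^k/C_G(t))<k-3$. By minimality of $n$, the set $F$ is finite.
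\end{proof}

\section{Groups of $2^\perp$ type}

\begin{prop}\label{odd}
Let $G$ be a connected group of finite Morley rank and $2^\perp$ type, acting definably, faithfully and transitively on an infinite set $X$. If $G$ has a generic orbit on $X^4$, then some involution has infinitely many fixed points.
\end{prop}

\begin{proof}
Suppose not. Then every nontrivial $2$-element has finitely many fixed points. Put $n=\rk X$, let $O$ be the generic orbit on $X^4$, and fix $\bar x=(x_1,x_2,x_3,x_4)\in O$.

\medskip\noindent
\textbf{Step 1.} \emph{If $T$ is a maximal $2$-torus and $1\ne u\in T$, then $\Fix(u)=\Fix(T)$.}

The connected group $d(T)$ centralises $u$. It therefore acts on the finite set $\Fix(u)$, and does so trivially. This proves the claim.

By (F2) and (F3), all nontrivial $2$-elements consequently have the same number of fixed points. Also $\Fix(u)=\Fix(u^2)$ for every $2$-element $u$ with $u^2\ne1$. In particular,
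\begin{equation}\label{swap}
\text{a $2$-element that interchanges two distinct points is an involution.}
\end{equation}

\medskip\noindent
\textbf{Step 2.} \emph{If an involution $a$ normalises a maximal $2$-torus $T$ and $\Fix(a)\ne\Fix(T)$, then $a$ inverts $T$.}

The group $T_0=\{tt^a:t\in T\}$ is a $2$-torus centralised by $a$. Suppose $T_0\ne1$. By (F4), $C_G(T_0)$ is connected, so it acts trivially on the finite set $\Fix(T_0)=\Fix(T)$. Thus $\Fix(T)\subseteq\Fix(a)$. These sets have the same size, so they are equal, a contradiction.

\medskip\noindent
\textbf{Step 3.} \emph{Maximal $2$-tori have Pr\"ufer rank $1$.}

By Lemma~\ref{sym}, some $2$-element induces $(34)$ on $\bar x$. Let $T$ be a maximal $2$-torus containing it, and put $\Delta=\Fix(T)$. By Step~1, $x_1,x_2\in\Delta$.

Let $H$ and $K$ be the setwise and pointwise stabilisers of $\{x_1,x_2\}$. Lemma~\ref{sym} gives $[H:K]=2$. The maximal $2$-tori of $K$ are conjugate, so the Frattini argument gives $H=KN_H(T)$. By (F1), some $2$-element $w\in N_H(T)$ interchanges $x_1$ and $x_2$. It is an involution by \eqref{swap}, and it inverts $T$ by Step~2.

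Thus $E=\{t\in T:t^2=1\}$ lies in $C_G(w)$. Embed $E$ in a Sylow $2$-subgroup of $C_G(w)$, and let $T'$ be the maximal $2$-torus of that subgroup. Then $E$ normalises $T'$. By (F3), some maximal $2$-torus of $G$ contains $w$, and it is conjugate to $T'$ within $C_G(w)$. So $T'$ is a maximal $2$-torus of $G$ containing $w$.

Every involution $a\in E$ satisfies
\[
\Fix(a)=\Delta\ne\Fix(w)=\Fix(T'),
\]
and hence inverts $T'$. If $E$ had two distinct involutions, their product would both centralise and invert $T'$, which is impossible. So $T$ has a unique involution. Call it $i$.

\medskip\noindent
\textbf{Step 4.} \emph{All involutions are conjugate, and each fixes exactly two points. Moreover, $G$ is transitive on the set $Q$ of ordered pairs of distinct commuting involutions.}

Conjugacy follows from (F2), (F3) and Step~3.

The finite group $N_G(T)/C_G(T)$ embeds in the unit group of the $2$-adic integers, whose torsion subgroup is $\{\pm1\}$. Thus $N_G(T)=C_G(T)\langle w\rangle$.

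The group $N_G(T)$ is transitive on $\Delta$, by Witt's classical argument. If $gx_1\in\Delta$, then $T$ and $g^{-1}Tg$ are maximal $2$-tori of $G_{x_1}$, so $gh\in N_G(T)$ for some $h\in G_{x_1}$. The connected group $C_G(T)$ acts trivially on $\Delta$. Hence $\Delta=\{x_1,x_2\}$.

By (F3) applied to $C_G(T)$, every $2$-element of $C_G(T)$ lies in $T$. Therefore $T\langle w\rangle$ is a Sylow $2$-subgroup of $G$, and also of $C_G(i)$. Its involutions other than $i$ form the coset $Tw$. This coset is a single $T$-class, since $w$ inverts the divisible group $T$. So every involution of $C_G(i)$ other than $i$ is $C_G(i)$-conjugate to $w$. This proves transitivity on $Q$.

All these conjugates of $w$ interchange the two points of $\Delta$, whereas $C_G^\circ(i)$ fixes both. Thus
\begin{equation}\label{unique}
i\text{ is the only involution of }C_G^\circ(i).
\end{equation}

\medskip\noindent
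\textbf{Step 5.} \emph{$C_G(i)$ has no generic orbit on $X^2$.}

Otherwise $C_G^\circ(i)$ has one too. Choose $(x,y)$ in it with $y\notin\{x,ix\}$. By Lemma~\ref{sym}, a $2$-element of $C_G^\circ(i)$ interchanges $x$ and $y$. By \eqref{swap} and \eqref{unique} this element is $i$, contrary to the choice of $y$.

\medskip
Let $I$ be the set of involutions of $G$. Put
\[
\iota=\rk I,\qquad \kappa=\rk\bigl(I\cap C_G(i)\bigr),
\]
so that $\rk Q=\iota+\kappa$. We now prove two incompatible inequalities.

\medskip\noindent
\textbf{Step 6.} $\iota\le2\kappa$.

We use the covariant map technique of \cite{BBC}. Let $B$ be the set of $b\in I$ such that no involution commutes with both $i$ and $b$. Counting pairs $(c,b)$ of involutions with $[i,c]=[c,b]=1$ gives $\rk(I\setminus B)\le2\kappa$.

Suppose $\iota>2\kappa$. Then $B$ is generic in $I$, so $Y=\{g\in G:i^g\in B\}$ is generic in $G$. For $b\in B$ put
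\[
A_b=\{g\in Z(C_G(ib)):g^i=g^{-1}\}.
\]
These are uniformly definable abelian groups, and $ib\in A_b$. An involution in $A_b$ would commute with $i$ and $b$, so there is none. Let $r_b$ be the unique square root of $ib$ in $A_b$. Then $i^{r_b}=ir_b^2=b$. We obtain a definable map
\[
\zeta:Y\to C_G(i),\qquad \zeta(g)=g\,r_{i^g}^{-1},
\]
satisfying $\zeta(cg)=c\,\zeta(g)$ for $c\in C_G(i)$.

The preimages of the finitely many cosets of $C_G^\circ(i)$ partition $Y$ and are translates of one another. So all are generic in $G$. Since $G$ is connected, there is only one coset. Then $w\in C_G^\circ(i)$, contradicting \eqref{unique}.

\medskip\noindent
\textbf{Step 7.} $\iota>2\kappa$.

Let $D$ be the pointwise stabiliser of $\bar x$. By Step~4 it has no involutions. Let $J_1,J_2,J_3$ be the sets of involutions inducing
\[
(12),\qquad(34),\qquad(12)(34)
\]
respectively on $\bar x$, and put $j_s=\rk J_s$. These sets are nonempty by Lemma~\ref{sym} and \eqref{swap}.

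If $a,a'\in J_s$, then $d(aa')\le D$, and the square root of $aa'$ in $d(aa')$ conjugates $a$ to $a'$. So each $J_s$ is a single $D$-class. Distinct elements of $J_s$ do not commute, since their product would be an involution of $D$.

For every $(a,b)\in J_1\times J_2$, exactly one $c\in J_3$ commutes with both $a$ and $b$. Indeed, by (F1), $d(ab)$ contains a $2$-element $c$ inducing $(12)(34)$. It is an involution by \eqref{swap}, so it commutes with $a$ and $b$. Any $c'\in J_3$ commuting with $a$ and $b$ centralises $d(ab)$. It therefore commutes with $c$, and equals $c$.

Put
\[
P=\{(a,b)\in J_1\times J_2:ab=ba\},\qquad \varphi=\rk P.
\]
This set is nonempty, as it contains $(a,ac)$ in the notation just used. Multiplication $P\to J_3$ is $D$-equivariant, so its fibres all have rank $\varphi-j_3$. The fibre over $c$ is in definable bijection with each of $J_1\cap C_G(c)$ and $J_2\cap C_G(c)$. Counting $J_1\times J_2$ according to the unique common commuting element $c$ gives $j_1+j_2=j_3+2(\varphi-j_3)$. This is a rank form of the Brauer--Wielandt formula:
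\begin{equation}\label{bw}
j_1+j_2+j_3=2\varphi .
\end{equation}

Now let $\bar x$ vary over $O$, and write $J_s(\bar x)$ and $P(\bar x)$. The set
\[
\{(\bar x,a,b):\bar x\in O,\ (a,b)\in P(\bar x)\}
\]
has rank $4n+\varphi$. It projects onto $Q$, because $G$ is transitive on $Q$. The fibres are finite, because $\Fix(b)=\{x_1,x_2\}$ and $\Fix(a)=\{x_3,x_4\}$. Hence
\begin{equation}\label{q}
4n+\varphi=\iota+\kappa .
\end{equation}

The set $W_s=\{(\bar x,a):\bar x\in O,\ a\in J_s(\bar x)\}$ is a single $G$-orbit of rank $4n+j_s$. Its fibre over $i$,
\[
Z_s=\{\bar x\in O:i\in J_s(\bar x)\},
\]
is therefore a single $C_G(i)$-orbit of rank $4n+j_s-\iota$.

A tuple in $Z_1$ has $x_2=ix_1$ and $\{x_3,x_4\}=\Fix(i)$. So $\rk Z_1\le n$, and likewise $\rk Z_2\le n$. The map $\bar x\mapsto(x_1,x_3)$ embeds $Z_3$ equivariantly in $X^2$, so $\rk Z_3<2n$ by Step~5. Adding these three bounds and using \eqref{bw} and \eqref{q}, we get
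\[
4n>12n+2\varphi-3\iota=4n+2\kappa-\iota .
\]
Thus $\iota>2\kappa$, contradicting Step~6.
\end{proof}

\section{Proof of Theorem \ref{A}}

Let $(G,X)$ be a minimal counterexample, and let $O$ be its generic orbit on $X^4$. In particular $\rk G\ge4n$. By Propositions~\ref{min} and~\ref{odd}, $G$ is not of $2^\perp$ type. So it contains a nontrivial connected definable elementary abelian $2$-subgroup $A$.

Let $N$ be a minimal nontrivial connected definable normal subgroup of $G$, and put $M=C_G^\circ(N)$. By Proposition~\ref{min}(b), $N$ is transitive, and so is $M$ unless it is trivial. Two commuting transitive permutation groups are regular and isomorphic. Thus
\begin{equation}\label{reg}
M\ne1\ \Longrightarrow\ M\cong N\ \text{ and }\ \rk M=\rk N=n .
\end{equation}
If $N$ had $2^\perp$ type, Lemma~\ref{alt} would give $A\le M$, contradicting \eqref{reg}. So $N$ is not of $2^\perp$ type. By (F5) there are two cases.

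\medskip\noindent
\textbf{Case 1: $N$ is abelian.}
By minimality, $N$ is an elementary abelian $2$-group. It is regular, and $C_G(N)=N$. Identify $X$ with $N$, written additively. Then $G$ acts by affine transformations.

If $U\le G$ is $3$-unipotent, then $NU$ is connected and solvable, hence nilpotent by (F5). So $U$ centralises $N$, and $U=1$. Thus $G$ has $3^\perp$ type.

Choose $(0,x,y,z)\in O$. By Lemma~\ref{sym}, some $3$-element $t$ fixes $0$ and permutes $x,y,z$ cyclically. It acts as an automorphism of $N$, and $C_N(t)$ is finite by Proposition~\ref{min}(c). The order $m$ of $t$ is odd, so $C_N(t)$ is the image of the endomorphism $1+t+\dots+t^{m-1}$. It is therefore connected, and hence zero.

Since $t$ fixes $x+y+z$, we get $x+y+z=0$. In exponent $2$, the relation $x_1+x_2+x_3+x_4=0$ is invariant under affine transformations. So it holds throughout $O$. This gives $\rk O\le3n$, a contradiction.

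\medskip\noindent
\textbf{Case 2: $Z=Z(N)$ is finite and $N/Z$ is simple.}
By (F6), $N/Z$ is algebraic over an algebraically closed field $K$ of characteristic $2$, and $G$ induces inner automorphisms on it. If $g$ centralises $N/Z$, then $x\mapsto[g,x]$ is a definable homomorphism from $N$ to $Z$. It is trivial, as $N$ is connected. Hence $G=NC_G(N)$, and $G=NM$ by connectedness.

If $M\ne1$, then \eqref{reg} gives $\rk G\le2n$, which is impossible. So $G=N$. The pair $(G/Z,X/Z)$ is again a minimal counterexample. We may therefore assume that $G$ is a simple algebraic group over $K$.

An elementary abelian $3$-subgroup of a linear group over $K$ is diagonalisable, hence finite. So $G$ has $3^\perp$ type, and Proposition~\ref{min}(c) applies with $p=3$.

By Lemma~\ref{sym}, some nontrivial $3$-element $t$ fixes a point $x$. It is semisimple, so it lies in a maximal algebraic torus $R$. The torus $R$ and its root subgroups $U_\alpha$ are definable and connected. Since $R$ acts on the finite set $\Fix(t)$, we have $R\le G_x$. We show that every $U_\alpha$ also fixes $x$.

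Suppose first that $G$ has Lie rank at least $2$. Then $R$ contains $(\mathbb Z/3\mathbb Z)^2$, so $\ker\alpha$ contains an element $s$ of order $3$. The connected group $U_\alpha$ centralises $s$. It therefore acts trivially on the finite set $\Fix(s)$, which contains $x$.

Suppose next that $G$ has Lie rank $1$. Then $4n\le\rk G=3\rk K$, so $n<\rk K=\rk U_\alpha$. Hence $U_\alpha\cap G_x\ne1$. As $R\le G_x$ is transitive by conjugation on $U_\alpha\setminus\{1\}$, we again get $U_\alpha\le G_x$.

The root subgroups generate $G$, so $G=G_x$. This contradiction proves Theorem~\ref{A}. \qed

\medskip
Corollary~\ref{B} is the case $k=4$, since a $4$-transitive group has only finitely many orbits on $X^4$.

\section{Proof of Theorem \ref{C}}

We extend the reduction to binding groups in \cite[\S2]{FJM} from pairs to quadruples. Work with imaginaries. Since $p$ is stationary, we may assume $A=\acl(A)$. Put $n=U(p)\ge2$, and suppose that $\nmdeg(p)\ge4$.

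By \cite[Proposition 3.3]{FM}, a finite rank type with $\nmdeg>1$ is almost internal to a non-locally modular minimal type. Thus $p$ is almost internal to a set $C$ as in the hypothesis, and so is interalgebraic with a stationary $C$-internal type. Interalgebraicity preserves $\nmdeg$ \cite[Lemma 3.1(c)]{FM}. We may therefore assume that $p$ is $C$-internal.

Let $\Omega$ be the set of realisations of $p$, and let $p^{(m)}$ be the type of $m$ independent realisations.

\medskip\noindent
\textbf{Claim.} \emph{For $1\le m\le4$, every realisation of $p^{(m)}$ is independent from $C$ over $A$.}

\begin{proof}
Let $m$ be least such that the claim fails, witnessed by $\bar a=(a_1,\dots,a_m)$. By stable embeddedness, $\dcl(A\bar a)\cap\dcl(AC)$ contains an element outside $A$. Since $C$ is strongly minimal and $C\cap A$ is infinite, its induced structure over $A$ weakly eliminates imaginaries. So there is
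\[
c\in\bigl(C\cap\acl(A\bar a)\bigr)\setminus A.
\]

Suppose $m=1$. Then $U(a_1/Ac)=n-1>0$. Take $a'$ realising a nonforking extension of the type of $a_1$ over $Ac$ to $Aca_1$. Then $U(a'/Aa_1)=n-1$, so $\nmdeg(p)=1$, a contradiction.

So the claim holds for $m=1$. A $C$-internal type weakly orthogonal to $C$ is isolated \cite[\S2]{FM}. Hence $\Omega$ is definable and, over further parameters, is in definable bijection with a set interpretable in $C$. On products of $\Omega$ and $C$, Morley rank is therefore finite, definable and equal to Lascar rank.

Now let $2\le m\le4$, and put $B=Aa_1\dots a_{m-1}$. By minimality of $m$, we have $c\notin\acl(B)$. Hence $\rk(a_m/Bc)=n-1$. Choose a formula $\theta(x,y)$ over $B$, implying $x\in\Omega$, such that $\theta(x,c)$ has rank $n-1$.

By definability of rank and strong minimality, $\theta(x,c')$ has rank $n-1$ for all but finitely many $c'\in C$. Choose such a $c'$ in $A$. We obtain a $B$-definable subset of $\Omega$ of rank $n-1$, and thus a nonalgebraic forking extension of $p$ over $B$. This gives $\nmdeg(p)\le m-1\le3$, a contradiction.
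\end{proof}

Let $G$ be the binding group of $p$ over $C$. It is definable and acts definably and faithfully on $\Omega$ \cite[\S2]{FM}. It is $C$-internal, so the action has finite Morley rank. By the claim, $G$ is transitive on the realisations of $p^{(m)}$ for each $m\le4$.

Let $\bar a$ realise $p^{(m)}$, where $1\le m\le3$, and let $F(\bar a)$ be the set of $b\in\Omega$ that fork with $\bar a$ over $A$. This set is the complement of an orbit of $G_{\bar a}$, so it is definable. Since $\nmdeg(p)\ge4$, it is contained in $\acl(A\bar a)$. By saturation it is finite.

After reordering, every element of $\Omega^4$ either realises $p^{(4)}$, or consists of such a tuple $\bar a$ followed by elements of $F(\bar a)$. Hence $G$ has finitely many orbits on $\Omega^4$. This contradicts Corollary~\ref{B}. \qed

\end{document}
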